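\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Os}{\mathcal O}
\renewcommand{\H}{\mathrm H}
\newcommand{\et}{\textrm{\'et}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Ac}{A_{\mathrm{cris}}}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
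\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\NS}{NS}

\begin{document}
\title{Coniveau with finite coefficients via Hodge--Tate theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex variety. We prove that the Hodge numbers of $X$ bound the coniveau filtration with $\Z/m$-coefficients just as they do with rational coefficients, up to an error independent of $m$. In particular, the unramified cohomology group $\H^n_{\nr}(X,\Z/m)$ contains $(\Z/m)^{2h^{n,0}}$ for every $m$. We also show that the Griffiths group of codimension $2$ cycles has finite torsion for all abelian threefolds and all rigid Calabi--Yau threefolds, and that the generalised Hodge and integral Mumford--Tate conjectures imply the same for every $X$. The proof combines an estimate for Hodge--Tate components, valid for any type of reduction, with a determinant computation for global Galois representations. This extends work of Bloch--Esnault and Farb--Kisin--Wolfson to all primes and all steps of the filtration, with the optimal rank.
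\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth connected projective variety over $\C$, with Hodge numbers $h^{a,b}$. We apply integral $p$-adic Hodge theory, at every prime $p$, to bound the coniveau filtration on the cohomology of $X$ with finite coefficients. This produces unramified classes of every order, and it gives finiteness theorems for torsion cycles modulo algebraic equivalence.

\subsection{Hodge numbers and coniveau}
\subsubsection{Main result}
For an abelian group $A$, the subgroup $N^c\H^n(X,A)$ consists of the classes that vanish outside some closed algebraic subset of codimension at least $c$. We fix integers $n,c$ with $1\le c\le (n+1)/2$ and set
$$h:=\sum_{j<c}h^{n-j,j}.$$
Hodge theory shows that $N^c\H^n(X,\Q)$ has codimension at least $2h$, see \cite{Gro69}. That argument gives nothing modulo $m$, because an integral class can become divisible on an open subset without vanishing there. We prove that the bound survives nonetheless.

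\begin{theorem}\label{thm:main}
There is an integer $M\ge 1$ such that, for every $m\geq 1$, the image of
$$\H^n(X,\Z)\longrightarrow \H^n(X,\Z/m)/N^c\H^n(X,\Z/m)$$
contains a subgroup isomorphic to $(\Z/m')^{2h}$, where $m'=m/\gcd(m,M)$.
\end{theorem}

The rank $2h$ is attained whenever $N^c\H^n(X,\Q)$ has codimension $2h$, so it cannot be improved in general.

\subsubsection{Applications to unramified cohomology and cycles}
Let $\H^n_{\nr}(X,A)\subseteq \H^n(\C(X),A)$ be the unramified cohomology of $X$.

\begin{corollary}\label{cor:unramified}
For all $n,m\geq 1$, the group $\H^n_{\nr}(X,\Z/m)$ contains $(\Z/m)^{2h^{n,0}}$. The image of $\H^n(X,\Z)\otimes\Q/\Z$ in $\H^n_{\nr}(X,\Q/\Z)$ contains $(\Q/\Z)^{2h^{n,0}}$.
\end{corollary}

For $n=1,2$ this reflects the classical relations $b_1=2q$ and $b_2-\rho\ge 2p_g$. For $n=3$, Colliot-Th\'el\`ene and Voisin \cite[\S4]{CV12} discuss the partly conjectural links between $\H^3(X,\Os_X)$, the maximal divisible subgroup of $\H^3_{\nr}(X,\Q/\Z)$, and the Griffiths group. Corollary \ref{cor:unramified} establishes one direction of the link between the first two, in every degree and at every prime: if $\H^n_{\nr}(X,\Q_p/\Z_p)$ is finite for a single $p$, then $\H^n(X,\Os_X)=0$.

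Let $\Griff^2(X)$ be the group of homologically trivial cycles of codimension $2$ modulo algebraic equivalence, and let $t$ be the dimension of $\H^3(X,\Q)/N^1$. It follows from \cite{MS82} that $\Griff^2(X)[m]$ has at most $m^t$ elements. This leaves open whether the whole torsion subgroup is finite.

\begin{corollary}\label{cor:griffiths}
There is a constant $C$ such that $\#\Griff^2(X)[m]\le C\,m^{t-2h^{3,0}}$ for all $m$. In particular, $\Griff^2(X)$ has finite torsion if $h^{2,1}=0$, for instance if $X$ is a rigid Calabi--Yau threefold.
\end{corollary}

The bound becomes exact, up to a bounded error, when the Galois group acts with large image. Let $G$ be the Mumford--Tate group of $\H^*(X,\Q)$, and let $G(\Z_p)$ be the stabiliser in $G(\Q_p)$ of the lattice $\H^*(X,\Z_p)/\text{torsion}$. Consider the following conditions.
\begin{enumerate}
\item[(H1)] Every Hodge substructure of $\H^n(X,\Q)$ with no component of type $(n-j,j)$ for $j<c$ lies in $N^c\H^n(X,\Q)$.
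\item[(H2)] Every Hodge endomorphism of $\H^n(X,\Q)$ is induced by an algebraic correspondence.
\item[(MT)] There is a model of $X$ over a finitely generated field $F\subseteq\C$ such that, for every $p$, the image of $\Gal(\overline F/F)$ is a subgroup of $G(\Z_p)$, of index bounded independently of $p$.
\end{enumerate}
The first two are cases of the generalised Hodge conjecture. The third is Serre's integral form of the Mumford--Tate conjecture, see \cite{CM20}.

\begin{theorem}\label{thm:exact}
Assume that \textup{(H1)}, \textup{(H2)} and \textup{(MT)} hold. Then there is an integer $M\geq 1$ such that, for every $m$, the group $M\cdot N^c\H^n(X,\Z/m)$ lies in the image of $N^c\H^n(X,\Z)$. If $(n,c)=(3,1)$, then $\Griff^2(X)$ has finite torsion.
\end{theorem}

\subsubsection{Comparison with previous results}
The idea of detecting classes of coniveau zero on a $p$-adic open subset is due to Bloch and Esnault \cite{BE96}. They prove $N^1\H^n(X,\Z/p)\neq\H^n(X,\Z/p)$ under hypotheses that include good ordinary reduction at $p$. Using prismatic cohomology, Farb, Kisin and Wolfson \cite[Theorem 4]{FKW} show that the quotient has dimension at least $h^{n,0}$ if $p>n+2$ and $X$ has good reduction over an unramified $p$-adic field. Scavia \cite{Sca24} applies this to Chow groups modulo $p$. Restriction to affine open subsets in $p$-adic cohomology is also the subject of work announced by Esnault, Kisin and Petrov, which is not used here.

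Theorem \ref{thm:main} goes beyond \cite{BE96,FKW} in three respects. It covers every prime, including small primes and primes of bad reduction. It covers every step of the filtration. Finally, it replaces $h$ by $2h$, which is new even for $c=1$ and $p$ large. The factor $2$ is what gives the finiteness in Corollary \ref{cor:griffiths}.

Torsion in Griffiths groups can be infinite in codimension at least $3$, by a theorem of Schreieder \cite{Schr}. In codimension $2$, Totaro's work \cite{Tot16} implies that each primary component has finite exponent for a very general principally polarised abelian threefold, see \cite[Appendix A]{CS26}. Characteristic zero is essential: Schoen \cite{Scho95} found abelian threefolds over $\overline\F_p$ whose Griffiths groups have non-zero divisible torsion.

\begin{remark}
We do not claim that one can take $M=1$ in Theorem \ref{thm:main}. We do not prove the converse to Corollary \ref{cor:unramified}, that $h^{n,0}=0$ forces the image of $\H^n(X,\Z)\otimes\Q/\Z$ to vanish. For arbitrary $X$, the finiteness of the torsion of $\Griff^2(X)$ remains conditional.
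\end{remark}

\subsection{Strategy}
\subsubsection{The local estimate}
Let $K$ be a finite extension of $\Q_p$, let $Y/K$ be smooth, projective and geometrically connected, and put $H:=\H^n_{\et}(Y_{\overline K},\Z_p)$. The Hodge--Tate decomposition reads
$$H\otimes\Cp=\bigoplus_b V_b,\qquad V_b\simeq \H^{n-b}(Y,\Omega^b)\otimes_K\Cp(-b).$$
Let $\pr$ be the projection onto $V_{>n-c}:=\bigoplus_{b>n-c}V_b$, and let $\Lambda\subseteq V_{>n-c}$ be the lattice spanned by $\pr(H)$ over the ring of integers of $\Cp$. For $\alpha\in H$ we set
$$v_Y(\alpha):=\sup\{s\in\Q\mid \pr(\alpha)\in p^s\Lambda\}\in[0,\infty].$$
Write $L_k\subseteq H$ for the preimage of $N^c\H^n_{\et}(Y_{\overline K},\Z/p^k)$.

\begin{theorem}\label{thm:local}
There is a constant $\delta$ such that $v_Y(\alpha)\ge k-\delta$ for all $k\geq1$ and $\alpha\in L_k$. If $Y$ has a smooth projective model whose Hodge cohomology is torsion-free, one can take $\delta=(n+1)/(p-1)$.
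\end{theorem}

The point is that $\delta$ does not depend on the closed subset supporting $\alpha$ modulo $p^k$. This comes from a depth argument on a semistable model.

\subsubsection{The global count}
Theorem \ref{thm:local} only sees a space of dimension $h$. To double this, we use all the places above $p$ together. Let $X_0/\Qb$ be smooth, projective and connected, and now put $H:=\H^n_{\et}(X_0,\Z_p)$. Each embedding $\iota:\Qb\to\Qb_p$ gives, by base change, a projection $\pr_\iota$, a lattice $\Lambda_\iota$ and a function $v_\iota$ on $H$. Set
$$v:=\inf_\iota v_\iota .$$
A vector in $\Z_p^{r}$ is called primitive if it is non-zero modulo $p$.

\begin{theorem}\label{thm:count}
For every $p$ there are $\alpha_1,\dots,\alpha_{2h}\in H$ and a constant $\varepsilon_p$ such that $v(\sum a_i\alpha_i)<\varepsilon_p$ for every primitive $(a_i)\in\Z_p^{2h}$. For all but finitely many $p$ one can take $\varepsilon_p=1/2$.
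\end{theorem}

The quotient of $H$ seen by $v$ contains all the large Hodge--Tate weights, at every place above $p$. The Weil conjectures force its average weight to be $n/2$, so it must contain many small weights as well. Computing the determinant of a Galois subquotient in these two ways goes back to Serre \cite{Ser72} and Faltings \cite{Fal83}.

\subsection{Special cases}
The hypotheses of Theorem \ref{thm:exact} can be checked for some abelian varieties, using Markman's theorem on Weil classes \cite{Mar25} and a theorem of Cadoret and Moonen \cite{CM20}.

\begin{theorem}\label{thm:abelian}
Let $A$ be a complex abelian threefold, or a complex abelian variety isogenous to a product of elliptic curves. Then the torsion subgroup of $\Griff^2(A)$ is finite.
\end{theorem}

See Remark \ref{rem:CM} for abelian varieties with complex multiplication.

\subsection{Organisation of the paper}
Section \ref{sec:local} contains the local estimate and Section \ref{sec:count} the global count. In Section \ref{sec:main} we specialise $X$ to a number field and deduce Theorem \ref{thm:main} and its corollaries. Theorem \ref{thm:exact} is proved in Section \ref{sec:exact}, and it is applied to abelian varieties in Section \ref{sec:abelian}.

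\subsection{Conventions}
We write $\Os$ for the ring of integers of $\Cp$ and $\mathfrak m$ for its maximal ideal, and we normalise $\val(p)=1$. For $s\in\Q$, the symbol $p^s$ denotes any element of valuation $s$. The representation $\Cp(-b)$ has weight $b$. The \emph{Hodge weights} are the multiset in which $b$ occurs $h^{b,n-b}$ times. A sub-multiset is \emph{admissible} if it contains every weight $b>n-c$ with its full multiplicity. Frobenius elements are geometric. For a complex $\mathcal F$, the quotient $\mathcal F/p^k$ is derived.

We use that $N^c$ is preserved by pull-back along any morphism of smooth varieties. Indeed, it is the Leray filtration for the map from the \'etale site to the Zariski site, see \cite[\S6]{BO74} and \cite{Par96}.

\section{Coniveau and the Hodge--Tate decomposition}\label{sec:local}
The aim of this section is Theorem \ref{thm:local}. Section \ref{subsec:HT} collects the integral Hodge--Tate theory that we need, Section \ref{subsec:depth} proves a depth lemma, and Section \ref{subsec:prooflocal} combines the two.

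\subsection{Recollection on integral Hodge--Tate theory}\label{subsec:HT}
Assume that $Y$ has a projective strictly semistable model $\mathcal Y/\Os_K$, which may be smooth. Let $\mathfrak Y$ be the $p$-adic completion of $\mathcal Y_{\Os}$, and let $\nu$ be the map from the pro-\'etale site of its adic generic fibre to $\mathfrak Y_{\et}$. With $\varpi:=\zeta_p-1$, put
$$\mathcal K:=\tau_{\le n}R\nu_*\widehat\Os^+\qquad\text{and}\qquad \widetilde\Omega:=L\eta_{\varpi}\mathcal K .$$

\begin{theorem}\label{thm:HT}\leavevmode
\begin{enumerate}
\item The complex $\widetilde\Omega$ lies in degrees $[0,n]$. For $0\le b\le n$, the sheaf $\mathcal H^b(\widetilde\Omega)$ is isomorphic to the vector bundle $\Omega^b_{\mathfrak Y}$ of logarithmic $b$-forms.
\item There are maps $a:\mathcal K\to\widetilde\Omega$ and $a':\widetilde\Omega\to\mathcal K$ whose two composites are $\varpi^n$.
\item The kernel and cokernel of $H\otimes\Os\to\H^n(\mathfrak Y,\mathcal K)$ are killed by $\mathfrak m$.
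\item After inverting $p$, the spectral sequence with $E_2^{i,b}=\H^i(\mathfrak Y,\mathcal H^b(\mathcal K))$ degenerates, and the image of $\H^n(\mathfrak Y,\tau_{\le j}\mathcal K)[1/p]$ in $H\otimes\Cp$ is $\bigoplus_{b\le j}V_b$.
\end{enumerate}
\end{theorem}
\begin{proof}
The functor $L\eta$ commutes with truncation \cite[Corollary 6.5]{BMS}. So (1) is \cite[Theorem 8.3]{BMS} in the smooth case and \cite[Theorem 4.11]{CK19} in general. Point (2) is \cite[Lemma 6.9]{BMS}. Point (3) follows from the primitive comparison theorem \cite[Theorem 5.1]{Sch13a} by passing to the limit. For (4), the term $E_2^{i,b}[1/p]$ with $b\le n$ is Galois-equivariantly $\H^i(Y,\Omega^b)\otimes\Cp(-b)$, by \cite[Proposition 3.23]{Sch13b}. There is no non-zero equivariant map between different Tate twists of $\Cp$ \cite{Tat67}, and both claims follow.
\end{proof}

\subsection{A depth lemma}\label{subsec:depth}
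Let $Z\subseteq Y_{\overline K}$ be closed of codimension at least $c$, and let $Z_0\subseteq\mathfrak Y$ be the special fibre of its closure.

\begin{lemma}\label{lem:depth}
If $\mathcal E$ is a vector bundle on $\mathfrak Y$, then $\H^i_{Z_0}(\mathfrak Y,\mathcal E/p^k)=0$ for $i<c$.
\end{lemma}
\begin{proof}
Let $K'/K$ be a finite extension over which $Z$ is defined. The closure of $Z$ is flat over $\Os_{K'}$, so $Z_0$ has codimension at least $c$ in the special fibre. The scheme $\mathcal Y\otimes\Os_{K'}/p^k$ is flat over an Artinian ring with Cohen--Macaulay fibre, hence is Cohen--Macaulay. Thus the local cohomology sheaves of its structure sheaf along $Z_0$ vanish in degrees less than $c$. This persists under the flat base change to $\Os/p^k$, and after tensoring with a vector bundle. Finally, \'etale and Zariski cohomology agree for quasi-coherent sheaves.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{subsec:prooflocal}
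\subsubsection{Reduction to the semistable case}
Enlarging $K$ changes neither $v_Y$ nor $L_k$. By \cite[Theorem 6.5]{dJ96}, we may therefore assume that there is an alteration $f:Y'\to Y$, where $Y'$ has a projective strictly semistable model. The map $f^*$ sends $L_k$ into the corresponding subgroup for $Y'$. It is Galois-equivariant and rationally injective, so it induces an injection $V_{>n-c}\to V'_{>n-c}$ compatible with the projections. The preimage of $\Lambda'$ is a lattice, hence lies in $p^{-s}\Lambda$ for some $s$. So $v_Y(\alpha)\ge v_{Y'}(f^*\alpha)-s$, and we may assume that we are in the setting of Section \ref{subsec:HT}.

\subsubsection{Divisibility}
Put $\mathcal Q:=\tau_{>n-c}\widetilde\Omega$ and $Q:=\H^n(\mathfrak Y,\mathcal Q)$, and consider
$$\gamma:H\longrightarrow\H^n(\mathfrak Y,\mathcal K)\xrightarrow{\ a\ }\H^n(\mathfrak Y,\widetilde\Omega)\longrightarrow Q .$$
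We claim that
\begin{equation}\label{eq:div}
\gamma(L_k)\subseteq p^kQ .
\end{equation}
Let $\alpha\in L_k$, and choose $Z$ of codimension at least $c$ outside which $\alpha$ vanishes modulo $p^k$. The adic generic fibre $U$ of $\mathfrak U:=\mathfrak Y\setminus Z_0$ does not meet $Z$. Hence $\alpha|_U$ is divisible by $p^k$ in $\H^n(U_{\text{pro\'et}},\widehat\Z_p)$. The map $\gamma$ is defined in the same way over $\mathfrak U$, compatibly with restriction. So the image of $\gamma(\alpha)$ in $\H^n(\mathfrak Y,\mathcal Q/p^k)$ vanishes on $\mathfrak U$.

The cohomology sheaves of $\mathcal Q/p^k$ are the $\Omega^b_{\mathfrak Y}/p^k$ with $n-c<b\le n$. Since $n-b<c$, Lemma \ref{lem:depth} gives $\H^n_{Z_0}(\mathfrak Y,\mathcal Q/p^k)=0$. Therefore $\gamma(\alpha)$ is already zero in $\H^n(\mathfrak Y,\mathcal Q/p^k)$, which proves \eqref{eq:div}.

\subsubsection{Comparison of lattices}
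By Theorem \ref{thm:HT}(2)--(4), the map $\gamma\otimes\Cp$ is the composite of $\pr$ with an isomorphism $V_{>n-c}\simeq Q[1/p]$. Under this isomorphism $\Lambda$ is the image of $H\otimes\Os$. In view of \eqref{eq:div}, it suffices to show that $p^\delta$ kills the cokernel of $H\otimes\Os\to Q$.

By Theorem \ref{thm:HT}(2) and (3), the cokernel of $H\otimes\Os\to\H^n(\mathfrak Y,\widetilde\Omega)$ is killed by $\mathfrak m\varpi^n$, hence by $\varpi^{n+1}$. The groups $\H^i(\mathfrak Y,\Omega^b_{\mathfrak Y})$ are finitely presented over the coherent ring $\Os$, so $Q$ is too. The cokernel of $\H^n(\mathfrak Y,\widetilde\Omega)\to Q$ is then finitely generated and torsion, so it is killed by a power of $p$. This proves the existence of $\delta$.

If $\mathcal Y$ is smooth with torsion-free Hodge cohomology, the spectral sequence for $\widetilde\Omega$ has a torsion-free second page and degenerates rationally. It therefore degenerates, and $\H^n(\mathfrak Y,\widetilde\Omega)\to Q$ is surjective. We can then take $\delta=\val(\varpi^{n+1})=(n+1)/(p-1)$. \qed

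\section{Weights of Galois quotients}\label{sec:count}
We now prove Theorem \ref{thm:count}. In Section \ref{subsec:FL} we determine the action of inertia on certain quotients modulo $p$. Section \ref{subsec:average} contains an elementary inequality, and the determinant computation is carried out in Section \ref{subsec:proofcount}.

\subsection{Inertia weights modulo $p$}\label{subsec:FL}
Let $K$ be unramified over $\Q_p$, with $p>2n+1$, and let $Y/K$ have good reduction. Put $\overline H:=H/\text{torsion}$, and let $\omega$ be the cyclotomic character modulo $p$. We only consider the action of inertia, so we work with Fontaine--Laffaille modules over the Witt vectors of $\overline\F_p$.

\subsubsection{Recollection on Fontaine--Laffaille theory}
The representation $\overline H(n)[1/p]$ is crystalline \cite{Fal89}, and $n\le p-2$. We use the following facts from \cite{FL82}; see also \cite{Bre99}.
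\begin{enumerate}
\item[(a)] There is a strongly divisible lattice $\mathcal M$ with $\overline H(n)=\Hom_{\Fil,\varphi}(\mathcal M,\Ac)$. The jumps of its filtration are the integers $n-b$, where $b$ runs over the Hodge weights.
\item[(b)] Modules killed by $p$ form an abelian category in which all morphisms are strict. On it, the functor $\mathbb T:=\Hom_{\Fil,\varphi}(-,\Ac/p)$ is exact and preserves dimension. One has $\mathbb T(\mathcal M/p)=\overline H(n)/p$, and every subrepresentation is $\mathbb T(\mathcal N)$ for a quotient $\mathcal N$ of $\mathcal M/p$.
\item[(c)] A simple object $\mathcal S$ has a basis $(e_j)_{j\in\Z/d}$ adapted to the filtration, with $e_j\in\Fil^{r_j}$ and $\varphi_{r_j}(e_j)=e_{j+1}$. Inertia acts on $\det\mathbb T(\mathcal S)$ by $\omega^{\sum r_j}$.
\end{enumerate}
Let $\xi:=[p^\flat]-p$. Then $\Ac/(p,\Fil^p)=\Os^\flat/\xi^p$, with $\val(\xi)=1$. For $r\le p-2$, the map $\varphi_r$ kills $\Fil^p$ modulo $p$, and on the quotient it is given by $\varphi_r(\xi^ry)=(-1)^ry^p$.

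\subsubsection{Quotients seen by $v_Y$}
\begin{proposition}\label{prop:inertia}
Let $W\subseteq \overline H$ be a Galois-stable subgroup containing $p\overline H$, on which $v_Y\ge1/2$. Then there is an admissible multiset $B$, with $\dim(\overline H/W)$ elements, such that inertia acts on $\det(\overline H/W)$ by $\omega^{-\sum_{b\in B}b}$.
\end{proposition}
\begin{proof}
Write $(W/p\overline H)(n)=\mathbb T(\mathcal N)$. Then $(\overline H/W)(n)=\mathbb T(\mathcal N'')$, where $\mathcal N''$ is the kernel of $\mathcal M/p\to\mathcal N$. Let $B$ consist of the $n-r$, where $r$ runs over the jumps of $\mathcal N''$. The formula for the determinant follows from (b) and (c). To see that $B$ is admissible, we must show that $\mathcal N$ has no jump $r<c$.

Suppose that it has one. Then some quotient $\mathcal N'$ of $\mathcal N$ has a simple subobject $\mathcal S$ with the jump $r$. By exactness, there is $f\in\mathbb T(\mathcal N')\subseteq\mathbb T(\mathcal N)$ with $f|_{\mathcal S}\ne0$. Let $x_j=\xi^{r_j}y_j$ be the image of $f(e_j)$ in $\Os^\flat/\xi^p$, so that $x_{j+1}=\pm y_j^p$.

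If $x_j=0$, then $x_{j+1}=0$. If $x_j\neq 0$ and $\val(x_j)>np/(p-1)$, then $x_{j+1}$ is either zero or of valuation $p(\val(x_j)-r_j)>\val(x_j)$. In both cases, going round the cycle shows that every $x_j$ is zero. Then $f(e_{j+1})=\varphi_{r_j}f(e_j)=0$ for all $j$, which is excluded. So every $x_j$ is non-zero of valuation at most $np/(p-1)$, and consequently
\begin{equation}\label{eq:small}
\val(y_j)\le n/(p-1)<1/2\quad\text{for all } j.
\end{equation}

Choose $j$ with $r_j=r$, and lift $e_j$ to $e\in\Fil^r\mathcal M$. Evaluation at $e$ gives an inertia-equivariant map
$$\rho:\overline H(n)\longrightarrow\gr^r\Ac=\Os\cdot\xi^r .$$
Since $\gr^r\Ac[1/p]\simeq\Cp(r)$, Tate's theorem shows that $\rho\otimes\Cp$ kills $V_b(n)$ unless $b=n-r$. As $n-r>n-c$, the map $\rho$ factors through $\pr$, and it sends $\Lambda(n)$ into $\Os\cdot\xi^r$. Let $\alpha\in W(n)$ lift $f$. Since $v_Y\ge 1/2$ on $W$, we get $\rho(\alpha)\in p^{1/2}\Os\cdot\xi^r$. But $\rho(\alpha)$ reduces to $y_j\xi^r$ under $\Os/p=\Os^\flat/\xi$, contradicting \eqref{eq:small}.
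\end{proof}

\subsection{An inequality for weights}\label{subsec:average}
\begin{lemma}\label{lem:average}
Let $F$ be a number field. For each place $w\mid p$ of $F$, let $B_w$ be an admissible multiset with $r$ elements and with sum $s_w$. If
\begin{equation}\label{eq:purity}
\sum_{w\mid p}[F_w:\Q_p]\,s_w=[F:\Q]\,\frac{nr}{2},
\end{equation}
then $r\ge2h$.
\end{lemma}
\begin{proof}
Consider the sum of $b-c+1$ over $b\in B_w$. It does not increase if we discard the weights in $[c,n-c]$ and add all the missing weights $b<c$. By Hodge symmetry, what remains consists of $h$ pairs $\{b,n-b\}$, each contributing $n-2c+2$. Hence $s_w-r(c-1)\ge h(n-2c+2)$. Averaging with \eqref{eq:purity} gives $r(n-2c+2)/2\ge h(n-2c+2)$, and $n-2c+2>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}\label{subsec:proofcount}
Choose a model of $X_0$ over a number field $F$. The function $v$ satisfies the ultrametric inequality and $v(a\alpha)=\val(a)+v(\alpha)$. The group $\Gal(\Qb/F)$ permutes the $v_\iota$, so it preserves $v$.

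\subsubsection{An arbitrary prime}
The submodule $H_\infty:=\{\alpha\mid v(\alpha)=\infty\}$ is saturated and Galois-stable. Let $P:=(H/H_\infty)[1/p]$, of dimension $r$, and let $B_w$ be its multiset of Hodge--Tate weights at $w$. Each $B_w$ is admissible, because every $\pr_\iota$ kills $H_\infty$.

The character $\chi:=\det P$ is Hodge--Tate of weight $s_w$ at $w$. Hence it agrees with the power $-s_w$ of the cyclotomic character on an open subgroup of inertia at $w$ \cite[Chapter III, Appendix]{Ser68}. At the places not above $p$, the image of inertia under $\chi$ is finite, and it is almost always trivial. Choose a prime $q\ne p$ such that the model has good reduction at all places $u\mid q$, and let $e_u$ be their ramification indices. For $N$ sufficiently divisible, Artin reciprocity applied to the principal id\`ele $q^N$ gives
\begin{equation}\label{eq:reciprocity}
\prod_{u\mid q}\chi(\Frob_u)^{Ne_u}=q^{N\sum_w[F_w:\Q_p]s_w}.
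\end{equation}
Each $\chi(\Frob_u)$ is a product of $r$ eigenvalues of Frobenius on $H[1/p]$. By \cite{Del74}, the left side is an algebraic integer of complex absolute value $q^{N[F:\Q]nr/2}$. Thus \eqref{eq:purity} holds, and $r\ge2h$.

Choose $\alpha_1,\dots,\alpha_{2h}\in H$ that are linearly independent modulo $H_\infty$. The sets $\{v\ge s\}$ are closed and decrease to $H_\infty$. The primitive combinations of the $\alpha_i$ form a compact set disjoint from $H_\infty$, so $v$ is bounded on them.

\subsubsection{Large primes}
Fix a prime $q$ above which the model has good reduction. For each place $u$ of bad reduction, there is an open subgroup of inertia at $u$ that acts unipotently on $H[1/p]$ for all $p$ not divisible by $u$ \cite[Proposition 6.3.2]{Ber97}. Let $N$ be the product of the indices of these subgroups.

Let $p>\max(q,2n+1)$ be unramified in $F$, with good reduction at all $w\mid p$. Put $W:=\{\alpha\in\overline H\mid v(\alpha)\ge1/2\}$, and let $r:=\dim(\overline H/W)$ and $\chi:=\det(\overline H/W)$. By Proposition \ref{prop:inertia}, there are admissible multisets $B_w$ with $r$ elements such that $\chi=\omega^{-s_w}$ on inertia at $w$. The character $\chi^N$ is unramified away from $p$. So \eqref{eq:reciprocity} holds in $\F_p$.

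The characteristic polynomials of the $\Frob_u$ for $u\mid q$ are integral and independent of $p$ \cite{Del74}. Hence the left side of \eqref{eq:reciprocity} is the reduction, modulo a prime above $p$, of an algebraic integer of absolute value $q^{N[F:\Q]nr/2}$ taken from a finite set independent of $p$. The exponent on the right is also bounded independently of $p$. For $p$ large, the congruence is therefore an equality of algebraic integers. Again \eqref{eq:purity} holds, and $r\ge2h$. Any $\alpha_1,\dots,\alpha_{2h}$ that are linearly independent in $\overline H/W$ have the required property. \qed

\section{Proof of the main result}\label{sec:main}
Section \ref{subsec:special} reduces us to a variety over $\Qb$. Theorem \ref{thm:main} is then proved in Section \ref{subsec:proofmain}, and its corollaries in Section \ref{subsec:proofcor}.

\subsection{Specialisation}\label{subsec:special}
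There is a smooth projective family $\mathcal X\to S$, over a smooth connected $\Qb$-variety, of which $X$ is a geometric generic fibre. Choose $s\in S(\Qb)$ and let $X_0:=\mathcal X_s$. It has the same Hodge numbers as $X$. Choose a valuation ring $V$ of $\C$ that dominates $\Os_{S,s}$ and has residue field $\Qb$. It is strictly henselian, and smooth and proper base change give isomorphisms $\H^n(X,\Z/m)\simeq\H^n_{\et}(X_0,\Z/m)$, compatible as $m$ varies.

\begin{lemma}\label{lem:special}
These isomorphisms carry $N^c\H^n(X,\Z/m)$ into $N^c\H^n_{\et}(X_0,\Z/m)$.
\end{lemma}
\begin{proof}
Let $\alpha$ vanish outside $Z\subseteq X$, of codimension at least $c$, and let $\mathcal U$ be the complement of the closure of $Z$ in $\mathcal X_V$. This closure is flat over $V$, so its special fibre has codimension at least $c$ in $X_0$. Since $V$ has algebraically closed fraction field, the inclusion $j$ of its generic point satisfies $Rj_*\Z/m=\Z/m$. By smooth base change, $\H^n_{\et}(\mathcal U,\Z/m)=\H^n_{\et}(\mathcal U_{\C},\Z/m)$. So the extension of $\alpha$ to $\mathcal X_V$ vanishes on $\mathcal U$, hence on the special fibre of $\mathcal U$.
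\end{proof}

From now on we identify $H=\H^n_{\et}(X_0,\Z_p)$ with $\H^n(X,\Z)\otimes\Z_p$, and we write $L_k\subseteq H$ for the preimage of $N^c\H^n(X,\Z/p^k)$. A model of $X_0$ over a number field has finitely many places above each prime. At almost all places it has good reduction with torsion-free Hodge cohomology. So Lemma \ref{lem:special} and Theorem \ref{thm:local} give constants $\delta_p$ such that
\begin{equation}\label{eq:key}
v(\alpha)\ge k-\delta_p\quad\text{for all }\alpha\in L_k,\qquad\text{and}\qquad\delta_p\le1/2\quad\text{for almost all }p.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proofmain}
Let $\alpha_1,\dots,\alpha_{2h}$ be as in Theorem \ref{thm:count}. Suppose that $\sum a_i\alpha_i\in L_k$, with the $a_i\in\Z_p$ not all zero, and let $a:=\min\val(a_i)$. Then $a+\varepsilon_p>k-\delta_p$ by \eqref{eq:key}. Hence $a\ge k-e_p$ for an integer $e_p\ge0$ independent of $k$, and we can take $e_p=0$ whenever $\delta_p+\varepsilon_p\le1$. For $k\ge e_p$, the finite abelian group $H/L_k$ thus has $(\Z/p^{k-e_p})^{2h}$ as a subquotient, hence as a subgroup. The image in Theorem \ref{thm:main} is the direct sum of the groups $H/L_k$ over the prime powers $p^k$ exactly dividing $m$. So $M:=\prod_pp^{e_p}$ works. \qed

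\subsection{Proofs of the corollaries}\label{subsec:proofcor}
Let $\mathcal H^n(A)$ be the Zariski sheaf associated with $U\mapsto\H^n(U,A)$, so that $\H^n_{\nr}(X,A)=\H^0(X,\mathcal H^n(A))$. The kernel of $\H^n(X,A)\to\H^n_{\nr}(X,A)$ is $N^1\H^n(X,A)$ \cite{BO74}. By the Bloch--Kato conjecture, now a theorem, $\mathcal H^n(\Z)$ is torsion-free and $\mathcal H^n(\Z)/m=\mathcal H^n(\Z/m)$ \cite[Th\'eor\`eme 3.1]{CV12}. In particular,
$$\H^n_{\nr}(X,\Z)/m\subseteq\H^n_{\nr}(X,\Z/m)=\H^n_{\nr}(X,\Q/\Z)[m].$$

\begin{proof}[Proof of Corollary \ref{cor:unramified}]
Let $I$ be the image of $\H^n(X,\Z)\otimes\Q/\Z$ in $\H^n_{\nr}(X,\Q/\Z)$. Theorem \ref{thm:main}, for $c=1$ and the modulus $Mm$, shows that $I[m]$ contains $(\Z/m)^{2h^{n,0}}$. This proves the first claim. The second follows because $I$ is a divisible torsion group.
\end{proof}

Let $T_\Z:=\H^3(X,\Z)/N^1$. It embeds in $\H^3_{\nr}(X,\Z)$, so it is free of rank $t$, and the quotient is $\Griff^2(X)$ \cite[Th\'eor\`eme 2.7]{CV12}. The snake lemma gives the known description (compare \cite{Kah12})
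\begin{equation}\label{eq:griff}
\Griff^2(X)[m]\simeq\ker\bigl(T_\Z/m\longrightarrow\H^3(X,\Z/m)/N^1\bigr).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:griffiths}]
By Theorem \ref{thm:main}, the image of the map in \eqref{eq:griff} has at least $(m/M)^{2h^{3,0}}$ elements. This gives the bound. If $h^{2,1}=0$, then $t\le b_3=2h^{3,0}$, so the order of $\Griff^2(X)[m]$ is bounded.
\end{proof}

\section{Varieties with large Galois image}\label{sec:exact}
This section proves Theorem \ref{thm:exact}, whose hypotheses we assume throughout. We describe the algebra generated by the Galois group in Section \ref{subsec:span}, show that $v$ detects its commutant in Section \ref{subsec:commutant}, and conclude in Section \ref{subsec:proofexact}.

Let $T:=\H^n(X,\Q)/N^c$, let $T_\Z$ be the image of $\H^n(X,\Z)$ in $T$, and put $T_p:=T_\Z\otimes\Z_p$. Let $D$ be the semisimple algebra of Hodge endomorphisms of $T$. Let $R\subseteq D$ be the order preserving $T_\Z$, and put $R_p:=R\otimes\Z_p$.

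\subsection{The algebra generated by the Galois group}\label{subsec:span}
\begin{lemma}\label{lem:span}
There is an integer $M_0\ge1$ such that, for every $p$, the $\Z_p$-span of the image of $\Gal(\overline F/F)$ in $\End(T_p)$ contains $M_0\End_{R_p}(T_p)$.
\end{lemma}
\begin{proof}
The group $G$ is connected and reductive, with commutant $D$ on $T$. So every Zariski-dense subset of $G(\Q)$ spans $\End_D(T)$. Let $B$ bound the indices in (MT). The elements $g^{B!}$ with $g\in G(\Q)$ are Zariski-dense, so finitely many of them, say the $g_i^{B!}$, span $\End_D(T)$. For almost all $p$, the $g_i$ lie in $G(\Z_p)$ and the $g_i^{B!}$ span $\End_{R_p}(T_p)$ over $\Z_p$. These powers then lie in the Galois image. For each remaining $p$, the Galois image is open in $G(\Z_p)$, hence Zariski-dense, and its span has finite index in $\End_{R_p}(T_p)$.
\end{proof}

\subsection{Detecting endomorphisms}\label{subsec:commutant}
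By (H2) and semisimplicity, a basis of $D$ is induced by correspondences on $X$. We choose the family of Section \ref{subsec:special} so that they extend over $S$, and we specialise them to $X_0$. For a fibre $Y$ of the family, put $\Phi(Y):=\bigoplus_{j<c}\H^j(Y,\Omega^{n-j})$.

The space $\Phi(X)$ is a summand of $T\otimes\C$, so the correspondences act on it through $D$. This action is faithful. Indeed, if $x\in D$ kills $\Phi(X)$, then $xT$ lifts to a Hodge substructure as in (H1), so $xT=0$. The spaces $\Phi(\mathcal X_s)$ form a vector bundle on $S$, on which $D$ therefore acts. Two-sided ideals of $D$ are generated by idempotents, and an idempotent has constant rank. So $D$ acts faithfully on $\Phi(X_0)$.

By \eqref{eq:key}, the function $v$ is infinite on $N^c\H^n(X,\Z)$. Hence $v$ and the $\pr_\iota$ factor through $T_p$. The Hodge--Tate comparison commutes with algebraic correspondences, see \cite{Fal89} and \cite[Theorem A1]{Tsu02}. So $R_p$ acts on $\Lambda_\iota$, the map $\pr_\iota$ is $R_p$-linear, and $\Lambda_\iota[1/p]\simeq\Phi(X_0)\otimes_{\Qb,\iota}\Cp$ as $D$-modules.

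\begin{lemma}\label{lem:detect}
There are constants $\eta_p$, zero for almost all $p$, with the following property: for every $x\in R_p\setminus pR_p$ there is $y\in T_p$ with $v(xy)\le\eta_p$.
\end{lemma}
\begin{proof}
We first show that only $0\in R_p$ kills every $\Lambda_\iota$. The annihilator in $D\otimes\Qb$ of all the Galois conjugates of $\Phi(X_0)$ is Galois-stable, hence defined over $\Q$. It is therefore zero, by faithfulness. As $\iota$ varies, the modules $\Phi(X_0)\otimes_\iota\Cp$ are the base changes of these conjugates along one fixed embedding. This proves the claim.

It follows that the closed sets $\{x\in R_p\mid v(xy)\ge s\text{ for all }y\}$ decrease to $\{0\}$. Since $R_p\setminus pR_p$ is compact, $\eta_p$ exists.

For almost all $p$, the ring $R/p$ is semisimple. For such $p$, let $I$ be the two-sided ideal of those $x\in R_p$ with $x\Lambda_\iota\subseteq\mathfrak m\Lambda_\iota$ for all $\iota$. Then $I/pR_p$ is generated by an idempotent, which lifts to an idempotent $e\in I$. Nakayama's lemma gives $e\Lambda_\iota=0$ for all $\iota$, so $e=0$ and $I=pR_p$. Since $\pr_\iota(T_p)$ spans $\Lambda_\iota$, we can take $\eta_p=0$.
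\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}\label{subsec:proofexact}
As $D$ is semisimple, there is an injective $R$-linear map $(\lambda_1,\dots,\lambda_d):T_\Z\to R^d$. The image $\overline L_k\subseteq T_p$ of $L_k$ is Galois-stable, because automorphisms of $\C$ over $F$ preserve codimension. Let $\alpha\in\overline L_k$ and $y\in T_p$. The map $z\mapsto\lambda_i(z)y$ is an $R_p$-linear endomorphism of $T_p$, so Lemma \ref{lem:span} gives $M_0\lambda_i(\alpha)y\in\overline L_k$. By \eqref{eq:key},
$$v(\lambda_i(\alpha)y)\ge k-\delta_p-\val(M_0)\quad\text{for all }y\in T_p .$$
By Lemma \ref{lem:detect}, each $\lambda_i(\alpha)$ lies in $p^aR_p$ for an integer $a\ge k-\delta_p-\val(M_0)-\eta_p$. For almost all $p$, this forces $a\ge k$. The cokernel of $T_\Z\to R^d$ has finite torsion. So there are integers $e_p\geq 0$, almost all zero, such that $p^{e_p}\overline L_k\subseteq p^kT_p$ for all $k$.

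Put $M_1:=\prod p^{e_p}$. Let $M_2$ be the order of the torsion subgroup of $\H^n(X,\Z)/N^c$, and let $M_3$ be that of $\H^{n+1}(X,\Z)$. If $\beta\in N^c\H^n(X,\Z/m)$, then $M_3\beta$ lifts to some $\alpha\in\H^n(X,\Z)$. The image of $M_1\alpha$ in $T_\Z$ is divisible by $m$, so
$$M_1M_2\alpha\in m\H^n(X,\Z)+N^c\H^n(X,\Z).$$
Thus $M:=M_1M_2M_3$ works. If $(n,c)=(3,1)$, then \eqref{eq:griff} shows that $M$ kills $\Griff^2(X)[m]$ for every $m$. The torsion subgroup is then $\Griff^2(X)[M]$, which is finite. \qed

\section{Abelian varieties}\label{sec:abelian}
We finish by proving Theorem \ref{thm:abelian}. The known results that we use are listed in Section \ref{subsec:known}. Condition (H1) is checked for threefolds in Section \ref{subsec:threefolds}, and the proof is completed in Section \ref{subsec:proofabelian}.

\subsection{Hodge classes and Galois images}\label{subsec:known}
Write $\Hg(A)$ for the Hodge group of a complex abelian variety $A$.

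\begin{theorem}\label{thm:known}
Let $A$ have dimension at most $3$, or be isogenous to a product of elliptic curves.
\begin{enumerate}
\item The group $\Hg(A)$ is the centraliser of $\End(A)$ in the symplectic group of a polarisation. The Hodge classes on all powers of $A$ are generated by divisors.
\item Condition \textup{(MT)} holds for $A$.
\end{enumerate}
Moreover, the Hodge conjecture holds for every complex abelian fourfold.
\end{theorem}
\begin{proof}
Point (1) is in \cite{MZ99}. The Mumford--Tate conjecture is known for elliptic curves and for simple abelian varieties of prime dimension, see \cite[\S2.4]{Lom16}, and it is stable under products \cite{Com19}. It implies (MT) by \cite[Theorem A]{CM20}. The last assertion is due to Markman \cite{Mar25}.
\end{proof}

\subsection{Hodge substructures of abelian threefolds}\label{subsec:threefolds}
Let $A$ be an abelian threefold and put $J:=\NS(A)\cdot\H^1(A,\Q)\subseteq N^1\H^3(A,\Q)$.

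\begin{lemma}\label{lem:ranktwo}
A simple Hodge substructure of $\H^3(A,\Q)/J$ with no component of type $(3,0)$ has dimension $2$.
\end{lemma}
\begin{proof}
We use Theorem \ref{thm:known}(1) throughout, and we work up to isogeny.

\emph{The case $A=E^3$.} Here $\H^3/J$ is a quotient of $\H^1(E)^{\otimes3}$. If $E$ has complex multiplication, all the simple summands have dimension $2$. Otherwise they are copies of $\H^1(E)(-1)$ and $\mathrm{Sym}^3\H^1(E)$, and the latter has a component of type $(3,0)$.

\emph{The other non-simple cases.} We can write $A=E\times B$, with $E$ an elliptic curve and $\Hom(E,B)=0$. Then $\Hg(A)=\Hg(E)\times\Hg(B)$. The Hodge structure $\H^3/J$ is a quotient of $\H^1(E)\otimes T_B$, where $T_B$ is the transcendental part of $\H^2(B,\Q)$. It suffices to show that this tensor product is simple. The algebra of Hodge endomorphisms of $T_B$ acts faithfully on the line $T_B^{2,0}$, so it is a field $D_B$. That of the tensor product is $\End(E)\otimes D_B$. This is a field unless $E$ has complex multiplication by a field $K$ that embeds in $D_B$.

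In that case, let $r:=\dim_KT_B$. The Hodge structure $\bigwedge^r_KT_B$ has dimension $1$ over $K$ and types $(r+1,r-1)$ and $(r-1,r+1)$. So it is isomorphic to a Tate twist of $\H^1(E)\otimes_K\H^1(E)$. But $\Hg(E)\times\{1\}$ acts trivially on the former and non-trivially on the latter, a contradiction.

\emph{The simple case.} The algebra $K:=\End(A)\otimes\Q$ is $\Q$, a totally real cubic field, an imaginary quadratic field or a sextic CM field. In the first two cases, $\Hg(A)_\C$ is $\mathrm{Sp}_6$ or $\mathrm{SL}_2^3$. Then $(\H^3/J)_\C$ is irreducible, and it contains $\H^{3,0}$.

If $K$ is imaginary quadratic, then $\H^1(A,\C)=U\oplus U^\vee$ and $\Hg(A)_\C=\mathrm{GL}(U)$, and we may assume that $\dim U^{1,0}=2$. The representation $(\H^3/J)_\C$ is the sum of four non-isomorphic irreducible ones: $\bigwedge^3U$, $(\bigwedge^2U\otimes U^\vee)/U$ and their duals. The second contains $\H^{3,0}$ and its dual contains $\H^{0,3}$. The two remaining summands together have dimension $2$.

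If $K$ is a sextic CM field, then $(\H^3/J)_\C$ is a sum of eight distinct characters of $\Hg(A)$, indexed by the CM types of $K$. Hodge substructures correspond to Galois-stable sets of CM types, and $\H^{3,0}$ corresponds to the type of $A$. An element of order $3$ in the Galois group of the normal closure fixes exactly two CM types. Together with complex conjugation, it permutes the other six transitively. So the Galois orbits have sizes $8$, or $6$ and $2$. The type of $A$ is not in an orbit of size $2$, since its reflex field would then be quadratic and $A$ would not be simple. The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abelian}}\label{subsec:proofabelian}
Take $(n,c)=(3,1)$. Conditions (H2) and (MT) hold by Theorem \ref{thm:known}. By Theorem \ref{thm:exact}, it remains to check (H1). By semisimplicity, we must show that every simple Hodge substructure $W$ of $\H^3(A,\Q)/N^1$ has a component of type $(3,0)$.

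Let $A$ be a threefold, and suppose that $W$ has no such component. Lift $W$ to $\H^3(A,\Q)$. By Lemma \ref{lem:ranktwo}, it is isomorphic to $\H^1(E',\Q)(-1)$ for an elliptic curve $E'$. Its inclusion in $\H^3(A,\Q)$ is given by a Hodge class of degree $4$ on the fourfold $E'\times A$. This class is algebraic by Theorem \ref{thm:known}. So $W$ is supported on the image in $A$ of a cycle of dimension $2$. Thus $W\subseteq N^1$, a contradiction.

Finally, let $A$ be a product of elliptic curves. Then $\H^3(A,\Q)$ is spanned by pull-backs from products of at most three factors. Products of fewer than three factors have $N^1\H^3=\H^3$. So $\H^3(A,\Q)/N^1$ is a quotient of a direct sum of the corresponding Hodge structures of abelian threefolds, and the previous case applies. \qed

\begin{remark}\label{rem:CM}
The recent preprint \cite{OAI26} proves the Hodge and generalised Hodge conjectures for abelian varieties with complex multiplication. Such varieties satisfy the Mumford--Tate conjecture, hence (MT). Granting \cite{OAI26}, Theorem \ref{thm:exact} therefore applies to all of them, for all $n$ and $c$. In particular, $\Griff^2$ has finite torsion for each of them. No other statement in this paper depends on \cite{OAI26}.
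\end{remark}

\begin{thebibliography}{BMS18}
\bibitem[BE96]{BE96} S.~Bloch and H.~Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. 304 (1996).
\bibitem[Ber97]{Ber97} P.~Berthelot, \emph{Alt\'erations de vari\'et\'es alg\'ebriques (d'apr\`es A.~J.~de Jong)}, Ast\'erisque 241 (1997).
\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[BO74]{BO74} S.~Bloch and A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'ENS 7 (1974).
\bibitem[Bre99]{Bre99} C.~Breuil, \emph{Une remarque sur les repr\'esentations locales $p$-adiques et les congruences entre formes modulaires de Hilbert}, Bull. Soc. Math. France 127 (1999).
\bibitem[\v CK19]{CK19} K.~\v Cesnavi\v cius and T.~Koshikawa, \emph{The $A_{\mathrm{inf}}$-cohomology in the semistable case}, Compos. Math. 155 (2019).
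\bibitem[CM20]{CM20} A.~Cadoret and B.~Moonen, \emph{Integral and adelic aspects of the Mumford--Tate conjecture}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[Com19]{Com19} J.~Commelin, \emph{The Mumford--Tate conjecture for products of abelian varieties}, Algebr. Geom. 6 (2019).
\bibitem[CS26]{CS26} J.-L.~Colliot-Th\'el\`ene and S.~Schreieder, \emph{Divisibility phenomena in motivic Bloch--Ogus theory}, arXiv:2605.22494.
\bibitem[CV12]{CV12} J.-L.~Colliot-Th\'el\`ene and C.~Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. 161 (2012).
\bibitem[Del74]{Del74} P.~Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).
\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
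\bibitem[Fal89]{Fal89} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem[FKW]{FKW} B.~Farb, M.~Kisin and J.~Wolfson, \emph{Essential dimension via prismatic cohomology}, Duke Math. J. 173 (2024); arXiv:2110.05534.
\bibitem[FL82]{FL82} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'ENS 15 (1982).
\bibitem[Gro69]{Gro69} A.~Grothendieck, \emph{Hodge's general conjecture is false for trivial reasons}, Topology 8 (1969).
\bibitem[Kah12]{Kah12} B.~Kahn, \emph{Classes de cycles motiviques \'etales}, Algebra Number Theory 6 (2012).
\bibitem[Lom16]{Lom16} D.~Lombardo, \emph{On the $\ell$-adic Galois representations attached to nonsimple abelian varieties}, Ann. Inst. Fourier 66 (2016).
\bibitem[Mar25]{Mar25} E.~Markman, \emph{Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}, arXiv:2502.03415.
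\bibitem[MS82]{MS82} A.~Merkurjev and A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem[MZ99]{MZ99} B.~Moonen and Yu.~Zarhin, \emph{Hodge classes on abelian varieties of low dimension}, Math. Ann. 315 (1999).
\bibitem[OAI26]{OAI26} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint (2026), github.com/openai/math.
\bibitem[Par96]{Par96} K.~Paranjape, \emph{Some spectral sequences for filtered complexes and applications}, J. Algebra 186 (1996).
\bibitem[Sca24]{Sca24} F.~Scavia, \emph{Varieties over $\Qb$ with infinite Chow groups modulo almost all primes}, J. Lond. Math. Soc. 110 (2024).
\bibitem[Sch95]{Scho95} C.~Schoen, \emph{On the computation of the cycle class map for nullhomologous cycles over the algebraic closure of a finite field}, Ann. Sci. \'ENS 28 (1995).
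\bibitem[Sch13a]{Sch13a} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch13b]{Sch13b} P.~Scholze, \emph{Perfectoid spaces: a survey}, in: Current developments in mathematics 2012, Int. Press, 2013.
\bibitem[Schr]{Schr} S.~Schreieder, \emph{Infinite torsion in Griffiths groups}, J. Eur. Math. Soc.; arXiv:2011.15047.
\bibitem[Ser68]{Ser68} J.-P.~Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.
\bibitem[Ser72]{Ser72} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem[Tat67]{Tat67} J.~Tate, \emph{$p$-divisible groups}, in: Proceedings of a conference on local fields, Springer, 1967.
\bibitem[Tot16]{Tot16} B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo $2$}, Ann. of Math. 183 (2016).
\bibitem[Tsu02]{Tsu02} T.~Tsuji, \emph{Semi-stable conjecture of Fontaine--Jannsen: a survey}, Ast\'erisque 279 (2002).
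\end{thebibliography}
\end{document}
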